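\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Theorem]{Remark}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\N{\mathbb{N}}\def\T{\mathbb{T}}
\def\E{\mathbb{E}}\def\Prob{\mathbb{P}}
\def\cC{\mathscr{C}}\def\cX{\mathscr{X}}\def\cS{\mathcal{S}}
\def\cI{\mathcal{I}}\def\cA{\mathcal{A}}
\def\sfP{\mathsf{P}}\def\sfK{\mathsf{K}}
\def\eps{\varepsilon}\def\1{\mathbf{1}}\def\d{\mathrm{d}}
\def\Re{\operatorname{Re}}

\title{Anomalous scaling of damped passive scalars\\
in stochastic Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the small-scale behavior of a passive scalar with finite lifetime
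that is advected by the stochastic Navier--Stokes equations in dimension two, or
by their hyperviscous version in dimension three. If $\mu$ is the damping rate and
$\Lambda$ the moment Lyapunov function of the backward Lagrangian flow, the
structure function of order $q>0$ scales with exponent
$\zeta_q=\min\{q,\Lambda^{-1}(q\mu)\}$. This proves, for these flows and a
white-in-time source, the multiscaling law predicted by Chertkov, by Nam et al.\
and by Neufeld et al. For all orders but at most one we obtain exact asymptotics
with a positive constant. When the damping exceeds the Lyapunov exponent of the
backward flow, the scalar gradient has a Pareto tail. Our approach carries the
Markov-modulated implicit renewal theory of Alsmeyer and Behme over to an
infinite-dimensional environment and to the nonlinear two-point motion.
\end{abstract}

\section{Introduction}

Advection equations with linear damping,
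\begin{equation}\label{eq:scalar}
\d g_t+u_t\cdot\nabla g_t\,\d t\ =\ -\mu g_t\,\d t+b\,\d B_t ,
\end{equation}
describe a substance that is carried by an incompressible flow $u$, supplied on
large scales by a random source, and removed at rate $\mu>0$. They go back to
Corrsin's study of first-order reactions \cite{Corrsin}. In oceanography, such
equations serve as models for the patchiness of plankton \cite{Abraham}. In
two-dimensional turbulence with Ekman friction, the vorticity obeys an equation of
the same form, and \eqref{eq:scalar} is the standard model for its cascade
\cite{Nam00,Boffetta}.

In these applications one measures the \emph{structure functions}, that is, the
moments of order $q$ of the increments of $g$ over a small distance $r$. If the
flow stretched at a constant rate $\lambda$, they would be of order $r^{\zeta_q}$
with $\zeta_q=q\min\{1,\mu/\lambda\}$; see \cite{NLH}. Chertkov \cite{Chertkov},
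Nam et al.\ \cite{Nam99} and Neufeld et al.\ \cite{NLHT} argued that fluctuations
of the stretching rate make $\zeta_q$ nonlinear in $q$, even for smooth $u$. In
its general form, their prediction reads
\begin{equation}\label{eq:prediction}
\zeta_q\ =\ \min\Big\{q,\ \inf_{h>0}\frac{\mathcal H(h)+q\mu}{h}\Big\},
\end{equation}
where $\mathcal H$ is the large deviation function of the finite-time Lyapunov
exponent; see also \cite{Boffetta,FGV}. This is one of the few quantitative
theories of intermittency. Its derivations use the linearized flow up to the time
at which two particles are macroscopically separated, and they do not control the
resulting error.

Rigorous work on scalar spectra in smooth flows has concentrated on $\mu=0$.
Bedrossian, Blumenthal and Punshon-Smith proved Lagrangian chaos \cite{BBPS1} and
exponential mixing \cite{BBPS2} for the stochastic Navier--Stokes equations. In
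\cite{BBPS3} they obtained a cumulative form of Batchelor's law, up to constants.
Refinements and other flows are treated in \cite{CR,LM,BC}. For $\mu=0$ the
predicted exponent is the same for all flows, and coarse bounds on the mixing rate
suffice to find it. For $\mu>0$ it depends on the whole large deviation function.
We know of no proof of \eqref{eq:prediction} for a velocity that solves a fluid
equation.

Our starting point is that $\nabla g$, followed along a particle path, solves a
Langevin equation whose coefficients are modulated by the Markov process formed by
the velocity field and the particle. Power laws for stationary affine recursions
are the subject of the theory of Kesten \cite{Kesten} and Goldie \cite{Goldie}.
Building on \cite{ABB}, Alsmeyer and Behme \cite{AB} extended this theory to
recursions and Langevin equations in a finite Markovian environment. They compare
the stationary solution with its image under the linear part of the dynamics.
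This gives a Markov renewal equation with an integrable defect, and the exponent
is read off from the dominant eigenvalue of a Cram\'er transform of the
environment.

We apply this idea to pairs of fluid particles, which raises three difficulties.
First, the environment is infinite-dimensional, and its Cram\'er transform is
needed for arbitrarily large exponents, whereas \cite{BBPS2} treats small ones by
perturbation. Second, the separation of two particles evolves only approximately
linearly, so that the defect is not a measure and can only be tested against
H\"older functions. Third, the defect has no sign, and positivity of the constant
needs a separate argument. Theorem~\ref{thm:irt} is an implicit renewal theorem
that admits such defects. From it we deduce \eqref{eq:prediction} in a sharp form,
stated as Theorem~\ref{thm:main}.

\section{Main results}\label{sec:main}

\emph{Setup.} Let $d\in\{2,3\}$ and $\T=\R^d/(2\pi\Z)^d$, with normalized Lebesgue
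measure $\d x$. We adopt the fluid models of \cite{BBPS2}:
\begin{equation}\label{eq:NS}
\d u_t+(\cA u_t+u_t\cdot\nabla u_t+\nabla p_t)\,\d t\ =\ Q\,\d W_t,\qquad
\operatorname{div}u_t=0 .
\end{equation}
Here $\cA=-\nu\Delta$ if $d=2$ and $\cA=-\nu'\Delta+\nu\Delta^2$ if $d=3$, with
arbitrary $\nu,\nu'>0$, and $W$ is a cylindrical Wiener process. The operator $Q$
is diagonal in the real divergence-free Fourier basis. Its eigenvalues at wave
vector $k$ are comparable to $|k|^{-\alpha}$ for some $\alpha>5d/2$. Fix
$\sigma\in(\alpha-2(d-1),\alpha-d/2)$ with $\sigma>d/2+3$, and let $H\subset C^3$
be the space of divergence-free fields in $H^\sigma$ with mean zero. Then
\eqref{eq:NS} defines a Markov process on $H$ with continuous paths and a unique
stationary law $m$; see \cite[Sect.~1.1]{BBPS2}. Under $\Prob$ the process
$(u_t)_{t\in\R}$ is stationary, and under $\Prob_u$ it starts from $u_0=u$.

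Let $\phi_{s,t}(x)$ be the position at time $t$ of the particle that is at $x$ at
time $s$. Let $b\in C^2(\T)$ be nonconstant, and let $B$ be a two-sided Brownian
motion independent of $u$. The stationary solution of \eqref{eq:scalar} at time
$0$ and its formal gradient are
\[
g(x)=\int_{-\infty}^0e^{\mu s}\,b(\phi_{0,s}(x))\,\d B_s,\qquad
G(x)=\int_{-\infty}^0e^{\mu s}\,\nabla(b\circ\phi_{0,s})(x)\,\d B_s .
\]
We define the structure functions and the moment Lyapunov function by
\begin{align}
\cS_q(w)&:=\E\int_\T|g(x+w)-g(x)|^q\,\d x,&&q>0,\notag\\
\Lambda(s)&:=\lim_{n\to\infty}\frac1n\log\E\int_\T\|D\phi_{0,-n}(x)\|^s\,\d x,
&&s\ge0.\label{eq:Lambda}
\end{align}
By Proposition~\ref{prop:Lambda}, $\Lambda$ is finite, analytic and strictly
convex, with $\Lambda(0)=0$, $\lambda:=\Lambda'(0)>0$ and $\Lambda(s)/s\to\infty$.
Therefore
\[
\kappa\ :=\ \max\{q\ge0:\ \Lambda(q)\le q\mu\}
\]
is finite, and $\kappa>0$ if and only if $\mu>\lambda$.

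\begin{Theorem}\label{thm:main}
Let $\mu>0$ and $\zeta_q:=\min\{q,\Lambda^{-1}(q\mu)\}$. Then
\[
\lim_{w\to0}\frac{\log\cS_q(w)}{\log|w|}\ =\ \zeta_q\qquad\text{for every }q>0.
\]
If $q\ne\kappa$, there is a continuous and strictly positive function $C_q$ on the
unit sphere such that
\begin{equation}\label{eq:main}
\lim_{r\downarrow0}\,r^{-\zeta_q}\cS_q(re)\ =\ C_q(e)\qquad\text{uniformly in }|e|=1 .
\end{equation}
The two regimes are as follows.
\begin{itemize}
\item[(a)] If $q>\kappa$, then $\zeta_q<q$ is the positive root of
$\Lambda(\zeta_q)=q\mu$. The function $q\mapsto\zeta_q$ is strictly concave on
$(\kappa,\infty)$, and $\zeta_q/q\to0$ as $q\to\infty$.
\item[(b)] If $q<\kappa$, then $\zeta_q=q$ and
$C_q(e)=\E\int|G(x)\cdot e|^q\,\d x$.
\end{itemize}
\end{Theorem}

The critical order $\kappa$ is the tail index of the gradient.

\begin{Theorem}\label{thm:gradient}
If $\mu>\lambda$, then the integral defining $G(x)$ converges for almost every
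$x$, and there is a constant $C\in(0,\infty)$ such that
\[
\lim_{t\to\infty}t^\kappa\int_\T\Prob[\,|G(x)|>t\,]\,\d x\ =\ C .
\]
\end{Theorem}

For $q=2$ we obtain the steepened Batchelor spectrum predicted in \cite{Nam99}.

\begin{Cor}\label{cor:spectrum}
If $\Lambda(2)>2\mu$, then $N^{\zeta_2}\sum_{|k|>N}\E|\hat g(k)|^2$ converges to a
finite positive limit as $N\to\infty$.
\end{Cor}

\begin{Rem}
Put $\mathcal H(h)=\sup_{s\ge0}(sh-\Lambda(s))$. For $s\ge0$, we have
$\Lambda(s)\le q\mu$ if and only if $sh\le\mathcal H(h)+q\mu$ for all $h>0$. Hence
our $\zeta_q$ is the exponent \eqref{eq:prediction}. The flatness
$\cS_{2q}/\cS_q^2$ diverges as a power of $1/|w|$ whenever $2q>\kappa$. So the
scalar is intermittent for every damping rate and every viscosity.
\end{Rem}

\begin{Rem}
Adding a diffusion term $\eps\Delta g_t\,\d t$ to \eqref{eq:scalar} replaces
$b\circ\phi_{0,s}$ in the formula for $g$ by an average over noisy trajectories.
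This average is bounded by $\|b\|_\infty$ and tends to $b\circ\phi_{0,s}$ as
$\eps\to0$. The structure functions of the diffusive model thus converge to
$\cS_q$, and the $\zeta_q$ are its inertial range exponents in the usual sense.
\end{Rem}

\begin{Rem}
At the single order $q=\kappa$ we determine the exponent but not the exact
asymptotics. We do not treat steady sources, or the active case in which $g$ is
the vorticity of $u$.
\end{Rem}

\section{An implicit renewal theorem in infinite-dimensional Markovian
environment}\label{sec:irt}

\emph{Setup.} Let $\cX=H\times\T\times\mathbb{RP}^{d-1}$. We represent directions
$v$ by unit vectors and write $\d v$ for the uniform probability measure. Given
$\xi=(u,x,v)\in\cX$, put
\[
x_t=\phi_{0,t}(x),\qquad S_t=\log|D\phi_{0,t}(x)v|,\qquad
v_t=e^{-S_t}D\phi_{0,t}(x)v .
\]
Then $\xi_t=(u_t,x_t,v_t)$ is a Markov process, with transition kernels $P_t$, and
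$(\xi_t,S_t)$ is a Markov-additive process.

A weight $V=V(u)\ge1$ will be fixed in Subsection~\ref{ss:moments}. Let $\cC$ be
the Banach space of continuous complex functions on $\cX$ with norm
$\|f\|=\sup|f|/V$. For $\gamma\in(0,1]$, let $\cC^\gamma\subset\cC$ consist of
those $f$ for which
\[
\|f\|_\gamma:=\|f\|+\sup\frac{|f(u,x,v)-f(u,x',v')|}
{V(u)\operatorname{dist}((x,v),(x',v'))^\gamma}\ <\ \infty .
\]
No regularity in $u$ beyond continuity is required, and $V\in\cC^1$. We have
\begin{equation}\label{eq:interp}
\|f\|_\gamma\ \le\ 3\,\|f\|^{1-\gamma}\|f\|_1^{\gamma}.
\end{equation}
The \emph{Cram\'er transform} of the environment is the family of operators
\[
\sfP_t(z)f(\xi):=\E_\xi\big[e^{-(d+z)S_t}f(\xi_t)\big],\qquad
\sfP(z):=\sfP_1(z),\qquad z\in\mathbb C .
\]
We show in Section~\ref{sec:pre} that $\sfP(s)$ has the simple dominant eigenvalue
$e^{\Lambda(s)}$ for $s\ge0$. The sign and the shift by $d$ come from time
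reversal.

\begin{Theorem}\label{thm:irt}
Let $s_0>0$ and $a(z)=a_0+a_1z$ with $a_0,a_1\in\R$. Let $\upsilon$ be a measure
on $\cX\times\R$, with coordinates $(\xi,\tau)$. Assume the following.
\begin{itemize}[leftmargin=1.2cm]
\item[\textsf{(B1)}] $\Lambda(s_0)=a(s_0)$ and $\Lambda'(s_0)>a_1$.
\item[\textsf{(B2)}] $\int Ve^{s\tau}\,\d\upsilon<\infty$ for $0<s<s_0$. Thus
$\cI(z;f):=\int f(\xi)e^{z\tau}\,\d\upsilon$ is defined for $f\in\cC$ and
$0<\Re z<s_0$.
\item[\textsf{(B3)}] For every $\gamma\in(0,1]$ there is $\eps>0$ such that the
defect
\[
\Delta(z;f)\ :=\ \cI(z;f)-e^{-a(z)}\,\cI(z;\sfP(z)f)
\]
extends to $0<\Re z<s_0+\eps$ as an analytic function with values in the dual of
$\cC^\gamma$.
\end{itemize}
Let $\psi$ and $\ell$ be the positive eigenfunction and eigenfunctional of
$\sfP(s_0)$, with $\ell(\psi)=1$. Then $\psi\in\cC^\gamma$ for some $\gamma>0$. Put
\[
C_*\ :=\ \frac{\Delta(s_0;\psi)}{\Lambda'(s_0)-a_1}.
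\]
For every nonnegative $f\in\cC^1$:
\begin{itemize}
\item[(a)] $\cI(z;f)-C_*\ell(f)/(s_0-z)$ extends analytically to a neighborhood of
the line $\Re z=s_0$;
\item[(b)] $\displaystyle\lim_{t\to\infty}e^{s_0t}\int
f(\xi)\1_{\{\tau>t\}}\,\d\upsilon=C_*\ell(f)/s_0$.
\end{itemize}
\end{Theorem}

\begin{Rem}
The definition of $\Delta$ is the Laplace transform of a Markov renewal equation,
and $C_*$ is the counterpart of the constants in \cite{Goldie,AB}. In those
papers the defect is an integrable function, and a renewal theorem is applied
after smoothing. Since our defect is only a functional on $\cC^\gamma$, we work
with transforms instead. For independent coefficients, transforms were used in
\cite{deCalan,BDGHU}.
\end{Rem}

\section{Prerequisites}\label{sec:pre}

Throughout, $C$ denotes a finite constant that may change from line to line.

\subsection{Moments, support and tightness}\label{ss:moments}

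Put $L_T=\exp\int_0^T\|\nabla u_t\|_\infty\,\d t$ and
$K_T=1+\sup_{0\le t\le T}\|u_t\|_{C^2}$. Both $\phi_{0,T}$ and its inverse are
$L_T$-Lipschitz, so that $e^{|S_T|}\le L_T$. Let
\[
V_{\beta,\eta}(u)=(1+\|u\|_H^2)^\beta\exp(\eta\|u\|_*^2),
\]
where $\|u\|_*$ is the $L^2$ norm of $\operatorname{curl}u$ if $d=2$, and of $u$
if $d=3$. Besides well-posedness, we use two published facts.
\begin{itemize}[leftmargin=1.2cm]
\item[\textsf{(F1)}] \cite[Lemma~3.7]{BBPS2} There are $\gamma_0,\eta_0>0$ such
that, for all $T>0$, $c,\beta\ge0$ and $0<\eta<\eta_0e^{-\gamma_0T}$,
\[
\E_u\Big[L_T^c\sup_{0\le t\le T}V_{\beta,\eta}(u_t)^{e^{\gamma_0t}}\Big]\ \le\
C\,V_{\beta,\eta}(u),\qquad u\in H.
\]
\item[\textsf{(F2)}] \cite[Sect.~2]{BBPS1} The process $(\xi_t)$ is strong Feller:
$P_tf$ is continuous for every $t>0$ and every bounded measurable $f$.
\end{itemize}
(In \cite{BBPS2}, \textsf{(F1)} is stated with $\|u_t\|_{H^r}$, $r<3$, in place of
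$\|\nabla u_t\|_\infty$. Our form follows by Sobolev embedding.)

Fix $\eta<\eta_0/2$, $\vartheta\in(e^{-\gamma_0},1)$ and
$\beta\ge1/(\vartheta-e^{-\gamma_0})$, and set $V=V_{\beta,\eta}$. Applying
\textsf{(F1)} with the parameters $2e^{-\gamma_0T}(\beta,\eta)$ gives
\begin{equation}\label{eq:mom2}
\E_u\big[L_T^c\,V(u_T)^2\big]\ \le\ C\,V(u)^{2e^{-\gamma_0T}},\qquad T>0 .
\end{equation}
It also gives $\E_uK_T^2\le CV_{1,\eta'}(u)$ for every small $\eta'>0$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq:mom}
\E_u\big[K_TL_T^c\,V(u_T)\big]\ \le\ C\,V(u)^\vartheta,\qquad T\ge1,
\end{equation}
where $C$ depends on $c$ and $T$. In particular $P_1V\le V/2+C$, and hence
$m(V)<\infty$.

\begin{Lemma}\label{lem:support}
\begin{itemize}
\item[(a)] The law of $(u_t)_{0\le t\le1}$ under $\Prob_u$ is weakly continuous in
$u$. Its support consists of all continuous paths in $H$ that start from $u$.
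\item[(b)] For $t\in(0,1]$ and $R<\infty$, the laws $P_t(\xi,\cdot)$ with
$V(u)\le R$ are tight.
\item[(c)] For every $\xi$, the law of $(\xi_1,S_1)$ under $\Prob_\xi$ charges
every nonempty open subset of $\cX\times\R$. For all $u$, $x$ and $e\ne0$, the law
of $D\phi_{0,1}(x)^{-1}e$ under $\Prob_u$ charges every nonempty open subset of
$\R^d$.
\end{itemize}
\end{Lemma}

\begin{proof}
The mild form of \eqref{eq:NS} is
\[
u_t=e^{-t\cA}u+Z_t-\int_0^te^{-(t-r)\cA}\mathcal B(u_r,u_r)\,\d r .
\]
Here $Z$ is the stochastic convolution, and the Leray-projected nonlinearity
$\mathcal B$ is a bounded bilinear map from $H\times H$ to $H^{\sigma-1}$. We have
$\|e^{-t\cA}\|_{H^{\sigma-1}\to H}\le Ct^{-1/2}$. By Gronwall's inequality, near
any solution on $[0,1]$ the solution depends continuously on
$(u,Z)\in H\times C([0,1];H)$. Every continuous path starting from $u$ solves the
equation for some continuous $Z$ with $Z_0=0$. Since $Q$ is injective, the
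Gaussian process $Z$ has full support among such paths. This proves (a).

The same formula bounds $u_t-Z_t$ in $H^{\sigma+1/2}$ in terms of
$\sup_{r\le t}\|u_r\|_H$. So (b) follows from \textsf{(F1)} and the compactness of
the embedding $H^{\sigma+1/2}\subset H^\sigma$.

For (c), note that any trace-free affine field agrees near a given point with a
smooth divergence-free field supported in a small ball. Such a field has mean
zero. Since $SL_d(\R)$ acts transitively on $\R^d\setminus\{0\}$, the flows of
these fields can carry any nonzero tangent vector of $\T$ to any other. Consider a
path that goes linearly from $u$ to $0$ on $[0,\frac13]$, follows such fields on
$[\frac13,\frac23]$, and goes linearly from $0$ to a prescribed $u'$ on
$[\frac23,1]$. The middle part can be chosen so that $D\phi_{0,1}$ maps a
prescribed nonzero tangent vector to another prescribed one. Now apply (a).
\end{proof}

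\subsection{The Cram\'er transform and its lattice type}

By \eqref{eq:mom2} and Lemma~\ref{lem:support}(a), $\sfP_t(z)$ is a bounded
operator on $\cC$ that depends analytically on $z$. The map
$(x,v)\mapsto(x_1,v_1,S_1)$ has Lipschitz constant at most $CK_1L_1^c$ for some
$c$. So \eqref{eq:mom} yields
\begin{equation}\label{eq:lip}
\|\sfP(z)f\|_1\ \le\ C\|f\|_1,\qquad\text{locally uniformly in }z .
\end{equation}
The compactness argument in the next proof follows a known pattern for
Feynman--Kac semigroups; see \cite{Wu,FRS}.

\begin{Prop}\label{prop:PF}
The operator $\sfP(z)$ is compact on $\cC$ for every $z$. For real $s$, its
spectral radius $\rho(s)$ is positive and is an algebraically simple eigenvalue,
and the rest of its spectrum lies in a strictly smaller disk. The eigenfunction
$\psi$ is positive everywhere. The eigenfunctional $\ell$ satisfies $\ell(f)>0$
whenever $f\ge0$ and $f\not\equiv0$. For real $y\ne0$, the spectral radius of
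$\sfP(s+iy)$ is smaller than $\rho(s)$.
\end{Prop}

\begin{proof}
We first show that, for measurable $\eps_n$ and $t\in(0,1]$,
\begin{equation}\label{eq:dini}
CV\ge\eps_n\downarrow0\ \text{ pointwise}\qquad\Longrightarrow\qquad
\sup_{\cX}\,\sfP_t(s)\eps_n/V\to0 .
\end{equation}
Put $h_n=(\eps_n/V)^2$. By \eqref{eq:mom2},
$\sfP_t(s)\eps_n\le CV^{e^{-\gamma_0t}}(P_th_n)^{1/2}$. It therefore suffices to
show that $P_th_n\to0$ uniformly on sublevel sets of $V$. By \textsf{(F2)} and
Dini's theorem, $P_{t/2}h_n\to0$ uniformly on compact sets. An application of
$P_{t/2}$ and Lemma~\ref{lem:support}(b) gives the claim.

Let $(\xi^i)$ be dense in $\cX$ and $m_0=\sum_i2^{-i}P_{1/2}(\xi^i,\cdot)$. By
\textsf{(F2)}, $P_{1/2}(\xi,\cdot)\ll m_0$ for every $\xi$. Given a bounded
sequence $(f_n)$ in $\cC$, pass to a subsequence along which $f_n/V$ converges
weakly$^*$ in $L^\infty(m_0)$. Then $\tilde f_n=\sfP_{1/2}(z)f_n$ converges
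pointwise to some $\tilde f$. By \eqref{eq:dini} with
$\eps_n=\sup_{j\ge n}|\tilde f_j-\tilde f|$, the sequence
$\sfP(z)f_n=\sfP_{1/2}(z)\tilde f_n$ converges in $\cC$. Thus $\sfP(z)$ is
compact.

Let $\varpi=m\otimes\d x\otimes\d v$. Jensen's inequality gives
$\varpi(\sfP(s)^n1)\ge e^{-Cn}$, so $\rho:=\rho(s)>0$. The Krein--Rutman theorem
provides nonzero $\psi\ge0$ and $\ell\ge0$ for the eigenvalue $\rho$. If $f\ge0$
and $f\not\equiv0$, then $\sfP(s)f>0$ everywhere by Lemma~\ref{lem:support}(c). In
particular $\psi>0$. Suppose that $\ell(f)=0$, and put $\eps_n=(V-n\sfP(s)f)^+$.
Then \eqref{eq:dini} gives
\[
\ell(V)\le\ell(\eps_n)=\rho^{-1}\ell(\sfP(s)\eps_n)\to0 ,
\]
which is impossible. So $\ell$ is strictly positive.

Finally, let $\sfP(s+iy)f=\omega f$ with $f\not\equiv0$ and $|\omega|\ge\rho$.
Then $\rho|f|\le|\omega f|\le\sfP(s)|f|$. Applying $\ell$ shows that both
inequalities are equalities. Hence $|f|>0$ everywhere, and
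$e^{-iyS_1}(f/|f|)(\xi_1)$ is $\Prob_\xi$-a.s.\ constant. By
Lemma~\ref{lem:support}(c) and continuity, $y=0$ and $f/|f|$ is constant, so that
$\omega=\rho$. We have also seen that an eigenfunction for $\rho$ vanishes
nowhere. Subtracting a multiple of $\psi$ that agrees with $f$ at one point shows
that $f$ is proportional to $\psi$. There is no Jordan block because
$\ell(\psi)>0$. The remaining assertions follow from compactness.
\end{proof}

\subsection{Time reversal and the moment Lyapunov function}

For $A\in SL_d(\R)$, the map $v\mapsto Av/|Av|$ has Jacobian $|Av|^{-d}$.
Consequently,
\begin{equation}\label{eq:jac}
(x,v)\mapsto(x_t,v_t)\quad\text{has Jacobian}\quad e^{-dS_t},
\end{equation}
and $\int|Av|^{-d-s}\,\d v=\int|A^{-1}v|^s\,\d v$ for all real $s$. Together with
stationarity and incompressibility, this gives the duality relation
\begin{equation}\label{eq:dual}
\varpi(\sfP(s)^n1)\ =\ \E\iint|D\phi_{0,-n}(x)v|^s\,\d v\,\d x .
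\end{equation}

\begin{Prop}\label{prop:Lambda}
The limit \eqref{eq:Lambda} exists and equals $\log\rho(s)$. The function
$\Lambda=\log\rho$ is analytic and strictly convex on $\R$. Moreover,
$\Lambda(0)=0$, $\Lambda'(0)>0$ and $\Lambda(s)/s\to\infty$ as $s\to\infty$.
\end{Prop}

\begin{proof}
By Proposition~\ref{prop:PF}, the left-hand side of \eqref{eq:dual} is asymptotic
to a positive multiple of $\rho(s)^n$. For $s\ge0$, the integral
$\int|Av|^s\,\d v$ is comparable to $\|A\|^s$. This proves the first assertion,
the convexity of $\log\rho$, and $\Lambda(0)=0$. Analyticity follows from the
perturbation theory of simple eigenvalues \cite[Ch.~VII]{Kato}. Also
$\Lambda(-d)=0$, because $\sfP(-d)=P_1$.

By \textsf{(F2)} and \eqref{eq:mom}, there are a nonempty open set $O$, a compact
set $K$ and a constant $c_0$ such that
$\Prob_\xi[\xi_1\in K,\,|S_1|<c_0]\ge1/4$ for all $\xi\in O$. For any $c>0$, the
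function $\xi\mapsto\Prob_\xi[\xi_1\in O,\,S_1<-c-c_0]$ is positive and lower
semicontinuous by Lemma~\ref{lem:support}. It is thus at least some $\delta_c>0$
on $K$. Hence $\Prob_\xi[\xi_2\in K,\,S_2<-c]\ge\delta_c/4$ on $K$. Iterating, we
find
\[
2\Lambda(s)\ \ge\ c\,(d+s)+\log(\delta_c/4),\qquad s\ge0 .
\]
As $c$ is arbitrary, $\Lambda(s)/s\to\infty$. So $\Lambda$ is analytic, convex and
not affine, and therefore strictly convex. Since $\Lambda(-d)=\Lambda(0)$, it
follows that $\Lambda'(0)>0$.
\end{proof}

By \eqref{eq:dual} and the differentiability of $\Lambda$ at $0$, the variables
$n^{-1}\log|D\phi_{0,-n}(x)v|$ converge in probability to $\lambda=\Lambda'(0)$.
Thus $\lambda$ is the top Lyapunov exponent of the backward flow.

\section{Proof of Theorem~\ref{thm:irt}}

Put $\sfK(z)=e^{-a(z)}\sfP(z)$, and fix a point $z_0=s_0+iy$. We define a scalar
analytic function $\omega(z)$ near $z_0$ such that, for some $\theta<1$,
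\begin{equation}\label{eq:gap}
\|\sfK(z)^n(\sfK(z)-\omega(z))\|\ \le\ C\theta^n\qquad
\text{for all $n$ and all $z$ near }z_0 .
\end{equation}

\textsc{Case 1.} $y\ne0$. By Proposition~\ref{prop:PF} and \textsf{(B1)},
$\sfK(z_0)$ has spectral radius less than $1$. We take $\omega\equiv0$.

\textsc{Case 2.} $y=0$. We take $\omega(z)=e^{\Lambda(z)-a(z)}$, the analytic
continuation of the simple eigenvalue $1$ of $\sfK(s_0)$. The operator
$\sfK(z)-\omega(z)$ maps into the complementary spectral subspace, on which the
powers of $\sfK(z)$ decay geometrically.

In both cases, let $f\in\cC^1$ and consider
\[
h(z)\ :=\ f+\sum_{n\ge0}\sfK(z)^n\big(\sfK(z)-\omega(z)\big)f .
\]
The $n$th term is $O(\theta^n)$ in $\cC$ by \eqref{eq:gap}, and $O(C^n)$ in
$\cC^1$ by \eqref{eq:lip}. By \eqref{eq:interp}, the series converges in
$\cC^\gamma$, uniformly near $z_0$, if $\gamma$ is so small that
$\theta^{1-\gamma}C^\gamma<1$. Each term is analytic in $\cC$ and locally bounded
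in $\cC^1$. By \eqref{eq:interp} and Cauchy's formula, it is analytic in
$\cC^\gamma$. Hence $h$ is an analytic function with values in $\cC^\gamma$.

Since $h-\sfK h=(1-\omega)f$, the definition of $\Delta$ gives
\begin{equation}\label{eq:cont}
(1-\omega(z))\,\cI(z;f)\ =\ \Delta(z;h(z))\qquad
\text{for $z$ near $z_0$ with }\Re z<s_0 .
\end{equation}
By \textsf{(B3)}, the right-hand side is analytic in a full neighborhood of $z_0$.
In Case 1, this continues $\cI(\cdot\,;f)$ across $z_0$. In Case 2,
\[
h(s_0)=\lim_{n\to\infty}\sfK(s_0)^nf=\ell(f)\psi,\qquad
1-\omega(z)\sim(\Lambda'(s_0)-a_1)(s_0-z).
\]
Taking $f=1$ shows that $\psi\in\cC^\gamma$, and (a) follows.

For (b) we use the Wiener--Ikehara theorem \cite[Ch.~III]{Korevaar}. It says that
if $A$ is nondecreasing, $\int_0^\infty e^{-pt}\,\d A(t)$ converges for
$\Re p>1$, and its difference from $c/(p-1)$ extends continuously to $\Re p\ge1$,
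then $e^{-t}A(t)\to c$. Take
\[
A(t)=\int f(\xi)\,e^{(s_0+1)\tau}\1_{\{0<\tau\le t\}}\,\d\upsilon .
\]
Near the line $\Re p=1$, its transform differs from $\cI(s_0+1-p;f)$ by the
contribution of $\{\tau\le0\}$, which is analytic there. By (a),
$e^{-t}A(t)\to C_*\ell(f)$. An integration by parts in
$\int_t^\infty e^{-(s_0+1)\tau}\,\d A(\tau)$ yields (b).\qed

\section{Proof of Theorem~\ref{thm:gradient}}\label{sec:gradient}

We use two elementary inequalities, here and in the following sections. For
$a_n\ge0$ and $s,\eps>0$,
\begin{equation}\label{eq:sum}
\Big(\sum_{n\ge0}a_n\Big)^{s/2}\ \le\ C\sum_{n\ge0}e^{\eps n}a_n^{s/2}.
\end{equation}
For $0\le a\le c$, $s=\Re z>0$ and $0<\eps\le\min(s,2)$,
\begin{equation}\label{eq:diff}
|c^{z/2}-a^{z/2}|\ \le\ \frac{|z|}{s}\,(c^{s/2}-a^{s/2})\ \le\
\frac{|z|}{s}\max\Big(1,\frac s2\Big)\,c^{(s-\eps)/2}(c-a)^{\eps/2}.
\end{equation}
Let $\hat L=\exp\int_{-1}^0\|\nabla u_t\|_\infty\,\d t$. By \eqref{eq:mom} and
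stationarity,
\begin{equation}\label{eq:Lhat}
\E[\hat L^cV(u_0)]<\infty\qquad\text{for all }c\ge0 .
\end{equation}

Given the velocity field, $G(x)\cdot v$ is a centered Gaussian variable with
variance
\[
\bar R(x,v)=\int_{-\infty}^0e^{2\mu t}\big(v\cdot\nabla(b\circ\phi_{0,t})(x)\big)^2\d t .
\]
Let $\bar R^{(n)}$ and $\bar R^{>n}$ be the contributions of $[-n-1,-n]$ and
$(-\infty,-n]$ to this integral. Then $\bar R^{(0)}\le C\hat L^2$. If $\bar R_n$
denotes the analog of $\bar R$ at time $n$, the chain rule gives the
Markov-modulated affine recursion
\[
\bar R_n(x_n,v_n)=e^{-2\mu n-2S_n}\bar R(x,v)+(\text{contribution of }[0,n]).
\]
By stationarity, \eqref{eq:jac} and the Markov property,
\begin{equation}\label{eq:shift1}
\E\iint f\,(\bar R^{>n})^{z/2}\,\d x\,\d v\ =\
e^{-z\mu n}\,\E\iint(\sfP(z)^nf)\,\bar R^{z/2}\,\d x\,\d v ,
\end{equation}
where functions on $\cX$ are evaluated at $(u_0,x,v)$. This holds for $z>0$ and
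$f\ge0$, and for complex $z$ whenever the integrals converge absolutely. The same
identity holds with $\bar R^{(n)}$ and $\bar R^{(0)}$ in place of $\bar R^{>n}$
and $\bar R$.

For $0<s<\kappa$ we have $\Lambda(s)<s\mu$ and
$\sfP(s)^nV\le Ce^{\Lambda(s)n}V$. So \eqref{eq:sum} and \eqref{eq:Lhat} give, for
some $\eps>0$,
\begin{equation}\label{eq:Gmom}
\E\iint V(u_0)(\bar R^{>n})^{s/2}\,\d x\,\d v\ \le\ Ce^{-\eps n},\qquad n\ge0 .
\end{equation}
In particular, $G(x)$ is well defined for almost every $x$.

Let $\upsilon$ be the law of $((u_0,x,v),\frac12\log\bar R)$ under
$\Prob\otimes\d x\otimes\d v$, restricted to $\{\bar R>0\}$. Take $s_0=\kappa$ and
$a(z)=\mu z$. Condition \textsf{(B1)} holds by strict convexity, and
\textsf{(B2)} by \eqref{eq:Gmom}. By \eqref{eq:shift1},
\[
\Delta(z;f)=\E\iint f\,\big(\bar R^{z/2}-(\bar R^{>1})^{z/2}\big)\,\d x\,\d v .
\]
Use \eqref{eq:diff} with $\eps=\min(1,\kappa/2)$, together with
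$\bar R-\bar R^{>1}\le C\hat L^2$, \eqref{eq:Lhat}, \eqref{eq:Gmom} and H\"older's
inequality. They show that the integral converges absolutely for
$\eps<\Re z<\kappa+\eps$, locally uniformly in $z$ and uniformly in $\|f\|\le1$.
This gives \textsf{(B3)}. The integrand of $\Delta(\kappa;\psi)$ is nonnegative,
and it is positive when $v\cdot\nabla b(x)\ne0$. Hence $C_*>0$.

Computing the conditional moments of $G\cdot v$ and averaging over $v$, we obtain
\[
\E\int|G(x)|^z\,\d x\ =\ 2^{z/2}\,\frac{\Gamma((z+d)/2)}{\Gamma(d/2)}\ \cI(z;1),
\qquad0<\Re z<\kappa .
\]
By Theorem~\ref{thm:irt}(a), the only singularity of this function on the line
$\Re z=\kappa$ is a simple pole at $\kappa$. The Wiener--Ikehara argument of the
previous section, applied to the law of $\log|G|$, completes the proof.\qed

\section{The two-point motion}\label{sec:two}

We identify a separation $w\in\T\setminus\{0\}$ with its representative in
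$(-\pi,\pi]^d$, and $\d w$ denotes Lebesgue measure on this cube. Put
\[
w_T=\phi_{0,T}(x+w)-\phi_{0,T}(x),\qquad \Pi_TF(u,x,w)=\E_uF(u_T,x_T,w_T).
\]
For $f\in\cC$ and $w\in\R^d\setminus\{0\}$, let
\[
f_z(u,x,w):=f(u,x,w/|w|)\,|w|^{-d-z},\qquad U_s(u,x,w):=V(u)\,|w|^{-d-s}.
\]

\subsection{Linearization}

\begin{Lemma}\label{lem:lin}
For $T\in\N$, $\gamma\in(0,1]$ and $f\in\cC^\gamma$, we have, locally uniformly in
$z$,
\[
\big|\Pi_Tf_z-(\sfP(z)^Tf)_z\big|\ \le\ C\|f\|_\gamma\,U_{\Re z-\gamma}.
\]
\end{Lemma}

\begin{proof}
With $\bar w_T=D\phi_{0,T}(x)w$, we have
$(\sfP(z)^Tf)_z=\E_uf_z(u_T,x_T,\bar w_T)$. Both $|w_T|$ and $|\bar w_T|$ lie
between $|w|/L_T$ and $L_T|w|$. Moreover,
\[
|w_T-\bar w_T|\le CK_TL_T^3|w|^2 .
\]
If $L_T|w|<1$, this follows from Taylor's formula and Gronwall's inequality.
Otherwise it follows from $|w_T-\bar w_T|\le2L_T|w|$. So the directions of $w_T$
and $\bar w_T$, and the logarithms of their lengths, differ by at most
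$CK_TL_T^4|w|$. Hence, for some $c$,
\[
|f_z(u_T,x_T,w_T)-f_z(u_T,x_T,\bar w_T)|\le
C\|f\|_\gamma V(u_T)K_TL_T^c\,|w|^{-d-\Re z+\gamma}.
\]
Take expectations and use \eqref{eq:mom}.
\end{proof}

Drift functions of the following type were introduced by Baxendale and Stroock
\cite{BS}, and are used for small exponents in \cite{BBPS2}.

\begin{Lemma}\label{lem:drift}
For $s,\eps>0$ there are $T\in\N$ and a function $\bar U$ such that
$U_s\le\bar U\le CU_s$ and $\Pi_T\bar U\le e^{(\Lambda(s)+\eps)T}\bar U$.
Consequently, $\Pi_nU_s\le Ce^{(\Lambda(s)+\eps)n}U_s$ for all $n\in\N$.
\end{Lemma}

\begin{proof}
Choose $T$ so large that $\sfP(s)^TV\le\frac c2V$, where
$c:=e^{(\Lambda(s)+\eps)T}>1$. Lemma~\ref{lem:lin} with $f=V$ gives
\[
\Pi_TU_s\ \le\ \tfrac c2U_s+CU_{s-1}\ \le\ cU_s+C_1V .
\]
By \eqref{eq:mom}, $\Pi_TV\le V/2+C_2$. Then $\bar U=U_s+2C_1V+2C_1C_2/(c-1)$ has
the required properties, since $|w|$ is bounded. For the last assertion, use also
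$\Pi_1U_s\le CU_s$.
\end{proof}

\subsection{The renewal equation}

Fix $q>0$. Given the velocity field, $g(x)-g(y)$ is a centered Gaussian variable
with variance
\[
R(x,y)=\int_{-\infty}^0e^{2\mu t}\big(b(\phi_{0,t}(x))-b(\phi_{0,t}(y))\big)^2\d t .
\]
Thus $\cS_q(w)=c_q\,\E\int R(x,x+w)^{q/2}\,\d x$, where $c_q$ is the $q$th
absolute moment of the standard normal law. Define $R^{(n)}$ and $R^{>n}$ as in
Section~\ref{sec:gradient}. Then $R^{(0)}(x,x+w)\le C\hat L^2|w|^2$. Below, these
variables are evaluated at $(x,x+w)$, and $F$ at $(u_0,x,w)$. Put
\[
M(F)=\E\iint F\,R^{q/2}\,\d x\,\d w,\qquad
N_T(F)=\E\iint F\,\big(R^{q/2}-(R^{>T})^{q/2}\big)\,\d x\,\d w .
\]
Both $M$ and $N_T$ are positive measures.

The variable $e^{2\mu T}R^{>T}(x,y)$ is the analog of $R$ at time $-T$, evaluated
at $(\phi_{0,-T}(x),\phi_{0,-T}(y))$. The flow preserves $\d x\,\d y$. So
stationarity and the Markov property give
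\begin{gather}
M(F)\ =\ e^{-q\mu T}M(\Pi_TF)+N_T(F),\label{eq:renewal}\\
\E\iint F\,(R^{(n)})^{q/2}\,\d x\,\d w\ =\
e^{-q\mu n}\,\E\iint(\Pi_nF)\,(R^{(0)})^{q/2}\,\d x\,\d w .\label{eq:shift2}
\end{gather}

The square root of $R$ is a pseudometric on $\T$. Hence $\cS_q$ is even, and
$\cS_q^{\min(1,1/q)}$ is subadditive. Averaging the inequality
$\cS_q(w)\le C(\cS_q(w')+\cS_q(w-w'))$ over $|w'|\le|w|$ yields
\begin{equation}\label{eq:avg}
\cS_q(w)\ \le\ C|w|^{-d}\int_{|w'|\le2|w|}\cS_q(w')\,\d w',\qquad|w|\le1 .
\end{equation}
The same holds with $R^{>n}$ in place of $R$, with the same constant.

\begin{Lemma}\label{lem:crude}
\begin{itemize}
\item[(a)] $M(U_s)<\infty$ for all $s<\zeta_q$.
\item[(b)] If $q<\kappa$, there is $\eps>0$ such that
$\E\int(R^{>n})^{q/2}\,\d x\le Ce^{-\eps n}|w|^q$ for all $n\ge0$ and $|w|\le1$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) We may assume that $s>0$. Then $s<q$ and $\Lambda(s)+2\eps<q\mu$ for some
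$\eps>0$. By \eqref{eq:sum}, \eqref{eq:shift2} and Lemma~\ref{lem:drift},
\[
M(U_s)\ \le\ C\sum_{n\ge0}e^{(\Lambda(s)+2\eps-q\mu)n}\;
\E[\hat L^qV(u_0)]\int|w|^{q-d-s}\,\d w\ <\ \infty .
\]

(b) Since $\Lambda(q)<q\mu$, we can choose $s>q$ and $\eps>0$ with
$\Lambda(s)+3\eps<q\mu$. For $F=\1_{\{|w|\le r\}}$, Lemma~\ref{lem:drift} gives
\[
\Pi_jF\ \le\ Ce^{(\Lambda(s)+\eps)j}\,V\min\{1,(r/|w|)^{d+s}\}.
\]
The integral of $|w|^q\min\{1,(r/|w|)^{d+s}\}$ is at most $Cr^{d+q}$. Summing over
$j\ge n$ as in (a), we get
$\E\iint F\,(R^{>n})^{q/2}\,\d x\,\d w\le Ce^{-\eps n}r^{d+q}$. Now apply
\eqref{eq:avg}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

The properties of $q\mapsto\zeta_q$ listed in the theorem follow from
Proposition~\ref{prop:Lambda}. For the asymptotics of $\cS_q$ we distinguish three
cases.

\medskip
\textsc{Case 1.} $q>\kappa$. Write $\zeta=\zeta_q$, so that $0<\zeta<q$ and
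$\Lambda(\zeta)=q\mu$. Let $\upsilon$ be the image of the measure $|w|^{-d}M$ under
\[
(u,x,w)\mapsto\big((u,x,w/|w|),\,-\log|w|\big).
\]
Then $\cI(z;f)=M(f_z)$. Take $s_0=\zeta$ and $a(z)\equiv q\mu$. Condition
\textsf{(B1)} is clear, and \textsf{(B2)} is Lemma~\ref{lem:crude}(a). By
\eqref{eq:renewal},
\begin{equation}\label{eq:defect}
\Delta(z;f)\ =\ N_1(f_z)+e^{-q\mu}M\big(\Pi_1f_z-(\sfP(z)f)_z\big).
\end{equation}
By Lemmata~\ref{lem:lin} and~\ref{lem:crude}(a), the second term is bounded by
$C\|f\|_\gamma$, locally uniformly in $\Re z<\zeta+\gamma$.

For the first term, put $\theta=\min(1,2/q)$. By \eqref{eq:diff} and H\"older's
inequality,
\[
N_1\big(U_{(1-\theta)s+\theta s'}\big)\ \le\ C\,M(U_s)^{1-\theta}
\Big(\E\iint U_{s'}\,\hat L^q|w|^q\,\d x\,\d w\Big)^{\theta}.
\]
This is finite whenever $s<\zeta$ and $s'<q$. So $|N_1(f_z)|\le C\|f\|$, locally
uniformly in $\Re z<\zeta+\theta(q-\zeta)$. Both integrands in \eqref{eq:defect}
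are analytic in $z$, and \textsf{(B3)} follows. Theorem~\ref{thm:irt}(b) now gives
\begin{equation}\label{eq:weak}
\lim_{r\downarrow0}\,r^{-\zeta}\,\E\iint_{|w|<r}f(u_0,x,w/|w|)\,R^{q/2}\,
\frac{\d x\,\d w}{|w|^d}\ =\ \frac{C_*\ell(f)}{\zeta}
\end{equation}
for every nonnegative $f\in\cC^1$.

Taking $f=1$ and using \eqref{eq:avg}, we find $\cS_q(w)\le C|w|^\zeta$. By
subadditivity, the functions $w\mapsto r^{-\zeta}\cS_q(rw)$ are then
equicontinuous and bounded on compact sets. Now apply \eqref{eq:weak} to functions
$f$ of the direction alone. It shows that the even measures
$r^{-\zeta}\cS_q(rw)|w|^{-d}\,\d w$ converge vaguely on $\R^d\setminus\{0\}$. This
identifies all limit points in the Arzel\`a--Ascoli theorem. Hence
$r^{-\zeta}\cS_q(r\,\cdot)$ converges locally uniformly to a continuous function
$C_q$, which is homogeneous of degree $\zeta$. This proves \eqref{eq:main}, except
for the positivity of $C_q$, which is shown below.

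\medskip
\textsc{Case 2.} $q<\kappa$. Split $g$ and $G$ into the contributions of $[-n,0]$
and of $(-\infty,-n]$. Consider the first contribution to
\[
r^{-1}\big(g(x+re)-g(x)\big)-G(x)\cdot e .
\]
It is conditionally centered Gaussian. Its conditional variance tends to $0$ as
$r\to0$, uniformly in $x$ and $e$, and is at most
$C\exp(2\int_{-n}^0\|\nabla u_t\|_\infty\,\d t)$. By dominated convergence, its
$q$th moment under $\Prob\otimes\d x$ tends to $0$. The $q$th moment of the second
contribution is at most $Ce^{-\eps n}$, uniformly in $r\le1$ and $e$, by
Lemma~\ref{lem:crude}(b) and \eqref{eq:Gmom}. Thus \eqref{eq:main} holds with
$C_q(e)=\E\int|G(x)\cdot e|^q\,\d x$, which is finite and continuous in $e$.

By Lemma~\ref{lem:support}(c), the quantity
$\nabla b(x)\cdot D\phi_{-1,0}(x)^{-1}e$ is nonzero with positive probability
whenever $\nabla b(x)\ne0$. So the conditional variance of $G\cdot e$ does not
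vanish identically, and $C_q(e)>0$.

\medskip
\textsc{Case 3.} $q=\kappa>0$. Lemma~\ref{lem:crude}(a) and \eqref{eq:avg} give
$\cS_q(w)\le C|w|^s$ for every $s<q$. By Case 2,
$\cS_q(w)\ge\cS_{q/2}(w)^2\ge c|w|^q$ for small $w$, with $c>0$. So the exponent
equals $q$.

\subsection*{Positivity of $C_*$}

We return to Case 1. By \eqref{eq:weak}, $C_*\ge0$. Suppose that $C_*=0$. By
Theorem~\ref{thm:irt}(a), $\cI(s;V)=M(U_s)$ stays bounded as $s\uparrow\zeta$.
Hence $M(U_\zeta)<\infty$ by Fatou's lemma. We obtain a contradiction from a
subharmonic function, in the spirit of \cite{BS}.

Let $\psi\in\cC^\gamma$ be the eigenfunction of $\sfP(\zeta)$. Choose
$s\in(0,\zeta)$ with $s>\zeta-\gamma$, and $\eps>0$ with $\Lambda(s)+\eps<q\mu$.
Take $T$ and $\bar U$ from Lemma~\ref{lem:drift}, and put
\[
c=e^{q\mu T}\ >\ c'=e^{(\Lambda(s)+\eps)T}.
\]
By Lemma~\ref{lem:lin}, $\Pi_T\psi_\zeta\ge c\,\psi_\zeta-C_1\bar U$ for some
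constant $C_1$. Since $\Pi_T\bar U\le c'\bar U$, the function
\[
F\ :=\ \psi_\zeta-\frac{C_1}{c-c'}\,\bar U
\]
satisfies $\Pi_TF\ge cF$, and therefore $\Pi_TF^+\ge cF^+$. By \eqref{eq:renewal},
\[
M(F^+)\ \ge\ M(F^+)+N_T(F^+).
\]
As $F^+\le CU_\zeta$, the left-hand side is finite, and so $N_T(F^+)=0$.

On the other hand, $\psi>0$ and $s<\zeta$. Hence, for each $(u,x,v)$, we have
$F(u,x,rv)>0$ for all small $r$. If $v\cdot\nabla b(x)\ne0$, then also
$b(x+rv)\ne b(x)$ for all small $r$, which implies $R>R^{>T}$. So the integrand of
$N_T(F^+)$ is positive on a set of positive measure. This contradiction shows that
$C_*>0$.

\subsection*{Positivity of $C_q$ in every direction}

Suppose that $C_q(e)=0$ for a unit vector $e$, so that $\cS_q(te)=o(|t|^\zeta)$.
We show that $R$ is then small in all directions, contrary to \eqref{eq:weak}.

Given $(u_t)_{t\le0}$, take $d$ conditionally independent continuations of the
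velocity to $[0,1]$, with time-one flow maps $\phi^1,\dots,\phi^d$. The maps
\[
\Theta^j_t(x)=(\phi^j)^{-1}\big(\phi^j(x)+te\big),\qquad t\in\R,
\]
preserve volume. If $R^j$ is the analog of $R$ at time $1$ for the $j$th
continuation, then $R(x,y)\le e^{2\mu}R^j(\phi^j(x),\phi^j(y))$. Therefore
\[
\E\int R(x,\Theta^j_t(x))^{q/2}\,\d x\ \le\ C\cS_q(te).
\]
For $\mathbf t\in\R^d$, let
$\Theta_{\mathbf t}=\Theta^d_{t_d}\circ\dots\circ\Theta^1_{t_1}$. The triangle
inequality for $\sqrt R$ and volume preservation give
\begin{equation}\label{eq:small}
\E\int\!\!\int_{|\mathbf t|<r}R(x,\Theta_{\mathbf t}(x))^{q/2}\,
\d\mathbf t\,\d x\ =\ o(r^{d+\zeta}).
\end{equation}

The derivative of $\mathbf t\mapsto\Theta_{\mathbf t}(x)$ at $0$ has columns
$D\phi^j(x)^{-1}e$. Let $E(x)$ be the event that, for each $j$, this column is at
distance less than $1/(4d)$ from the $j$th basis vector, and $\phi^j$ and its
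inverse have first and second derivatives of supremum norm less than a constant
$K$. On $E(x)$, and for $r$ small depending only on $K$, the derivative is within
$1/2$ of the identity on $\{|\mathbf t|<r\}$. The map is then injective on this
ball, has bounded Jacobian, and covers the ball of radius $r/2$ around $x$.

By Lemma~\ref{lem:support}, the conditional probability of $E(x)$ given the past
is a lower semicontinuous function of $(u_0,x)$. For large $K$ it is not
identically zero. It thus dominates a Lipschitz function $f(u,x)\ge0$ with
$f\not\equiv0$. Since $R$ depends only on the past, \eqref{eq:small} implies
\[
\E\iint_{|w|<r/2}f(u_0,x)\,R^{q/2}\,\d x\,\d w\ =\ o(r^{d+\zeta}).
\]
But $C_*\ell(f)>0$. By \eqref{eq:weak}, the contribution of $r/4\le|w|<r/2$ alone
is of order $r^{d+\zeta}$. This contradiction completes the proof of
Theorem~\ref{thm:main}.\qed

\subsection*{Proof of Corollary~\ref{cor:spectrum}}

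The assumption means that $\kappa<2$, so $\zeta:=\zeta_2\in(0,2)$. By Parseval's
identity,
\[
N^\zeta\cS_2(w/N)=\int(1-\cos w\cdot y)\,\upsilon_N(\d y),\qquad
\upsilon_N:=2N^\zeta\sum_{k\ne0}\E|\hat g(k)|^2\,\delta_{k/N}.
\]
Thus $\exp(-N^\zeta\cS_2(\cdot/N))$ is the characteristic function of a symmetric
compound Poisson law. By Theorem~\ref{thm:main}, these laws converge weakly to the
law with characteristic function $e^{-C_2}$, where $C_2$ is extended homogeneously
of degree $\zeta$. The limit is a nondegenerate $\zeta$-stable law. Its L\'evy
measure is nonzero and homogeneous, so it gives finite positive mass to
$\{|y|>1\}$ and no mass to the unit sphere. By \cite[Thm.~8.7]{Sato},
$\upsilon_N(|y|>1)$ converges to that mass.\qed

\end{document}
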